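\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title[Topological susceptibility of the $O(3)$ model]{Divergence of the topological susceptibility in the two-dimensional $O(3)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topological susceptibility of the two-dimensional nearest-neighbor $O(3)$ model is shown to have no finite continuum limit, for every definition of the topological charge that has finite range and gives the degree on smooth fields. The proof establishes, as a lower bound in the full Gibbs measure, the semiclassical formula for the density of small instantons. The divergence was previously supported by semiclassical calculations and simulations.
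\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The two-dimensional $O(3)$ model, also called the classical Heisenberg model, is a model of random maps from the plane into the sphere $S^2$. Physicists use it as a testing ground for four-dimensional gauge theories, with which it shares asymptotic freedom, a mass gap and a topological charge. The charge is the degree of the map. Its variance per unit area is the topological susceptibility $\chi$. If $\xi$ denotes the correlation length, then $\chi\xi^2$ is the susceptibility in physical units. The question of whether this number stays finite in the continuum limit goes back to Berg and L\"uscher~\cite{bl81}.

There are two heuristic reasons to expect that it does not. First, the lattice has charged configurations, called dislocations, whose energy is smaller than the continuum minimum $4\pi$~\cite{luscher82}. One can try to remove these by smoothing the field before measuring its charge. Second, one-loop expansions around the instantons of Belavin and Polyakov~\cite{bp75} predict that instantons of size $\rho$ occur with density proportional to $d\rho/\rho$, which is not integrable at zero~\cite{jevicki77, ffs79, bl79}. The question has been studied numerically for four decades, for example in~\cite{blatter96, bietenholz18, berni20, bonanno23}, and the evidence favors divergence. To our knowledge there has been no proof, for any definition of the charge. The continuum limit of the spin field itself was constructed only recently~\cite{openai26}. This paper proves the divergence, and shows that both mechanisms are present.

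\subsection{Main result}
Let $N$ be even, and let $\mathbb{T}_N:=\zz^2/N\zz^2$. A configuration $s$ assigns a unit vector $s_x\in S^2$ to each $x\in\mathbb{T}_N$. Its energy is
\[
H(s):=\sum_{xy}(1-s_x\cdot s_y),
\]
where the sum runs once over each nearest-neighbor edge. The $O(3)$ model at inverse temperature $\beta$ is the probability measure $\mu$ with density proportional to $e^{-\beta H}$ with respect to the product of uniform measures. We write $\mu(X)$ for the expected value of $X$. The continuum limit is $\beta\to\infty$. The standard unit of mass in this limit, given by two-loop perturbation theory up to a constant factor, is
\[
m:=\beta e^{-2\pi\beta}.
\]

A lattice configuration has no canonical degree, so we allow a general definition. Take $R\ge1$ and $0<\delta<1/2$. A real function $Q$ of the configuration will be called a \emph{charge with range $R$ and tolerance $\delta$} if it has two properties.
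\begin{enumerate}
\item[(i)] $Q=\sum_x q_x$, where $q_x$ is a bounded measurable function of the spins within distance $R$ of $x$.
\item[(ii)] If $u:\rr^2/N\zz^2\to S^2$ is $(\delta/R)$-Lipschitz and $|s_x-u(x)|\le\delta$ for all $x\in\mathbb{T}_N$, then $Q(s)=\deg u$.
\end{enumerate}
The basic example is the geometric charge of~\cite{bl81}, which is the degree of the interpolation of $s$ by spherical triangles. One may also apply this charge after block averaging, or after $k$ checkerboard sweeps of cooling, in which a spin is replaced by the normalized sum of its neighbors. These operations preserve small spherical caps, so (ii) holds with a universal $\delta$, and with $R$ proportional to the block size or to $k$. A fixed number of steps of a discretized gradient flow is covered too, with $\delta$ depending on the number of steps. The susceptibility of $Q$ is
\[
\chi:=N^{-2}\var(Q).
\]

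\begin{thm}\label{mainthm}
For each $\delta$ there are positive constants $c$, $C$ and $\beta_0$ with the following property. Suppose that $\beta\ge\beta_0$ and $N\ge\beta^3$. Let $Q$ be any charge with tolerance $\delta$ and range $R\le\beta^{0.55}$. Then
\begin{equation}\label{mainbd}
\chi\ \ge\ p:=c\,m^2\bigl(e^{c\beta/R^2}+\log\beta\bigr).
\end{equation}
Moreover,
\begin{equation}\label{anticonc}
\sup_{k\in\rr}\mu(Q=k)\le\frac{C}{N\sqrt p}+\frac1\beta.
\end{equation}
\end{thm}

The two terms in \eqref{mainbd} correspond to the two mechanisms. For fixed $R$, the first term makes $\chi/m^2$ grow like a power of the cutoff $1/m$. It comes from the fact that the lattice lowers the energy of an instanton of size $\rho$ by an amount of order $\rho^{-2}$. If the smoothing is increased with $\beta$ so that $R\gg\beta^{1/2}$, this effect disappears. The second term shows that $\chi/m^2$ diverges anyway, because each dyadic range of sizes between a multiple of $R$ and $\beta^{0.56}$ contributes at least a constant multiple of $m^2$. This is the law $d\rho/\rho$, as a lower bound and with the predicted power of $\beta$.

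To restate the result in terms of the true correlation length, we use the preprint~\cite{openai26}. It is not used in the proof of Theorem~\ref{mainthm}. Let $G_\beta(x)$ be the expected value of $s_0^1s_x^1$ in the limit $N\to\infty$, and let
\[
\xi^2:=\frac{\sum_x|x|^2G_\beta(x)}{4\sum_xG_\beta(x)}.
\]
By \cite[Theorems 1.1 and 1.2]{openai26}, these quantities exist and are finite for large $\beta$. Moreover, there are an integer $b>1$, positive numbers $B_n$, and inverse temperatures
\begin{equation}\label{trajectory}
\beta_n=\frac{\log b}{2\pi}\,n+O(\log n)
\end{equation}
such that the fields $f\mapsto B_nb^{-2n}\sum_xf(b^{-n}x)s_x$, for $f\in C_c^\infty(\rr^2)$, converge with all their moments. The two-point function of the limit has finite and positive total mass and second moment. This limit is the continuum $O(3)$ model.

\begin{cor}\label{maincor}
Let $\beta\to\infty$ along the sequence \eqref{trajectory}, with $\delta$ fixed, $N\ge\beta^3$ and $R=o(\sqrt{\beta/\log\beta})$. Then $\chi\xi^2\to\infty$. If $R$ is fixed, then there is $\varepsilon>0$ such that eventually $\chi\xi^2\ge\xi^{\varepsilon}$. In either case, if $N/\xi$ is bounded away from zero, then $\sup_k\mu(Q=k)\to0$.
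\end{cor}

The last assertion says that on a torus of fixed physical size, the probability of every topological sector tends to zero. Thus the divergence is not an effect of rare configurations.

\subsection{Open problems}
Theorem~\ref{mainthm} is only a lower bound. For the geometric charge, L\"uscher's argument~\cite{luscher82} predicts that $-\beta^{-1}\log\chi$ tends to the least energy of a dislocation, which is about $6.69$. We do not determine this exponent.

Our method does not reach smoothing radii comparable to a power of $\xi$, such as those simulated in~\cite{bietenholz18}, and it treats only the nearest-neighbor action. One expects the law $d\rho/\rho$ to persist up to $\rho$ of order $\xi$. This would replace $\log\beta$ in \eqref{mainbd} by $\log(\xi/R)$.

\subsection{Organization of the paper}
An instanton is inserted by rotating each spin of a nearly constant configuration. The small fluctuations of the spins then become a complex field in a magnetic field of total flux $4\pi$. This geometry is described in Section~\ref{geosec}. The resulting Gaussian integral is estimated up to a constant factor in Section~\ref{gausssec}. Section~\ref{compsec} compares the spins with the Gaussian field. A lower bound for the probability of one instanton is derived in Section~\ref{onesec}, and Theorem~\ref{mainthm} and Corollary~\ref{maincor} are proved in Section~\ref{proofsec}.

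\section{Instantons on the lattice}\label{geosec}

\subsection{Notation}
Throughout, $\beta$ is sufficiently large, and $C$ and $c$ denote positive constants whose values may vary. They are universal until Section~\ref{proofsec}, where they may depend on $\delta$. Let $\Lambda_r:=[-r,r]^2\cap\zz^2$, and put
\[
K:=\beta^{0.001},\qquad L_1:=\lfloor\beta^{0.58}\rfloor,\qquad L_2:=\lfloor\beta^{0.6}\rfloor,\qquad L:=\lfloor\beta^2\rfloor,\qquad \Lambda:=\Lambda_{L_2}.
\]
Since $N\ge\beta^3$, we may regard $\Lambda_{5L}$ as a subset of the torus. The size of an instanton will be an integer $\rho$ with
\[
\rho_0\le\rho\le\beta^{0.56},
\]
where $\rho_0$ is a large universal constant. Let $\ell(z):=\rho+|z|$. For functions on $\Lambda_\rho$ with values in $\cc$ or $\rr^3$, let $\ip{\cdot,\cdot}_\rho$ be the usual inner product divided by $|\Lambda_\rho|$, and let $\|\cdot\|_\rho$ be the corresponding norm. A $1$-form is a real function on oriented edges that changes sign under reversal.

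\subsection{The profiles}
Identify $\rr^2$ with $\cc$ and $\rr^3$ with $\cc\times\rr$. We call the first factor horizontal, and let $\nn:=(0,1)$ be the north pole. Let
\[
\Theta(w):=\frac{(2w,\,1-|w|^2)}{1+|w|^2},\qquad\Theta(\infty):=-\nn.
\]
Fix a smooth $\eta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For $\lambda\in[1,2]$ and $\zeta\in[0,1]^2$, define
\begin{equation}\label{udef}
u(z):=\Theta\Bigl(\eta(|z|/L)\,\frac{\lambda\rho}{z-\rho\zeta}\Bigr).
\end{equation}
A \emph{profile of size $\rho$} is a map $Ou$, with $O\in SO(3)$ and $u$ as in \eqref{udef}. Profiles are constant for $|z|\ge L$. They all have the same degree, which is $1$ or $-1$ according to the choice of orientation. By scaling,
\begin{equation}\label{uder}
|u-\nn|\le C\rho/\ell,\qquad|\nabla^ku|\le C_k\,\rho/\ell^{k+1}\quad(k\ge1).
\end{equation}
Write $u_x=u(x)$, and let $\epsilon_{xy}:=1-u_x\cdot u_y$, so that $H(u)=\sum_{xy}\epsilon_{xy}$.

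\begin{lmm}\label{energylmm}
There is a universal $c_0>0$ such that
\[
H(u)=4\pi-\frac{c_0}{\lambda^2\rho^2}+O(\rho^{-4}+\rho^2L^{-2}).
\]
In particular, $\beta H(u)\le4\pi\beta-c\beta/\rho^2+1$.
\end{lmm}
\begin{proof}
Let $v$ be the map \eqref{udef} without the cutoff $\eta$. By \eqref{uder}, which also holds for $v$, the energies of $u$ and of $v$ on $\zz^2$ differ by $O(\rho^2/L^2)$. Let $e_1,e_2$ be the coordinate vectors. By Taylor expansion,
\[
f_j(z):=\tfrac12|v(z+\tfrac12e_j)-v(z-\tfrac12e_j)|^2=\tfrac12|\partial_jv|^2+\tfrac1{24}\partial_jv\cdot\partial_j^3v+O(\rho^2\ell^{-8}).
\]
By Poisson summation, the sum of $f_j$ over a translate of $\zz^2$ differs from its integral by at most $C\|\Delta^2f_j\|_{L^1}\le C\rho^{-4}$. Thus the energy of $v$ is
\[
\frac12\int|\nabla v|^2-\frac1{24}\sum_{j}\int|\partial_j^2v|^2+O(\rho^{-4}).
\]
The first term is $4\pi$, since $v$ is conformal and covers the sphere once. The second is $-c_0/(\lambda\rho)^2$ by scaling.
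\end{proof}

The profiles of a given size depend on six parameters. The next lemma selects profiles that can be told apart in the presence of thermal noise.

\begin{lmm}\label{codelmm}
There is a set $\mc U_\rho$ of at least $c\beta^3$ profiles of size $\rho$ such that for every $u\in\mc U_\rho$,
\[
\sum_{u'\in\mc U_\rho\setminus\{u\}}\exp\bigl(-\beta\|u'-u\|_\rho^2/8\bigr)\le\frac1{10}.
\]
\end{lmm}
\begin{proof}
Let $d$ be the product distance on $\mc M:=SO(3)\times[1,2]\times[0,1]^2$. For $\tau=(O,\lambda,\zeta)\in\mc M$, let $v_\tau(y):=O\Theta(\lambda/(y-\zeta))$ on $[-1,1]^2$. Then
\[
\sqrt8/|\nabla v_\tau(y)|=\lambda+|y-\zeta|^2/\lambda.
\]
So $\lambda$ and $\zeta$ can be recovered smoothly from $v_\tau$. The same then holds for $O$, since the image of $v_\tau$ has nonempty interior. Thus $\tau\mapsto v_\tau$ is a smooth injective immersion. By compactness, the quotients $(v_\tau-v_{\tau'})/d(\tau,\tau')$ are bounded in $C^1$ and bounded away from zero in $L^2$. Approximating integrals by Riemann sums, we see that the corresponding profiles satisfy $\|u-u'\|_\rho\ge c\,d(\tau,\tau')$ if $\rho_0$ is large.

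Take a maximal $A\beta^{-1/2}$-separated subset of $\mc M$. It has at least $cA^{-6}\beta^3$ points, and at most $Cj^6$ of them lie within distance $(j+1)A\beta^{-1/2}$ of a given one. The sum in the statement is therefore at most $C\sum_{j\ge1}j^6e^{-cA^2j^2}$. This is at most $1/10$ if $A$ is a large constant.
\end{proof}

\subsection{The connection}\label{connsec}
Fix $u$ as in \eqref{udef}. Let $g_x$ be the rotation that takes $\nn$ to $u_x$ along a shortest great circle arc. Thus $g_x$ is the identity for $|x|\ge L$. For neighbors $x$ and $y$, let $\Pi_{xy}$ be the rotation that takes $u_y$ to $u_x$ in the same way. Let $Z_t$ be the rotation about $\nn$ that multiplies the horizontal coordinate by $e^{it}$. Since $g_x^{-1}\Pi_{xy}g_y$ fixes $\nn$, it equals $Z_{a_{xy}}$ for a $1$-form $a$ with $|a_{xy}|\le\pi$. Therefore
\begin{equation}\label{factor}
g_x^{-1}g_y=T_{xy}Z_{a_{xy}},
\end{equation}
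where $T_{xy}:=g_x^{-1}\Pi_{xy}^{-1}g_x$ is a rotation about a horizontal axis, through the angle between $u_x$ and $u_y$. We will also need the truncated form
\[
\alpha_{xy}:=\eta(|x+y|/L_1)\,a_{xy},
\]
which is supported in $\Lambda_{L_1}$. For a face $f$ of $\zz^2$, let $B_f\in(-\pi,\pi]$ be the sum of $\alpha$ around $f$, counterclockwise and modulo $2\pi$.

\begin{lmm}\label{connlmm}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\sum_{xy}\alpha_{xy}^2\le C\log\beta$, and the sum of $a_{xy}^2$ over the edges where $a\ne\alpha$ is at most $C\beta^{-0.08}$.
\item[(b)] $\sum_fB_f^2\le C\rho^{-2}$.
\item[(c)] Let $E_{xy}:=\mathrm{diag}(e^{i\alpha_{xy}},e^{-i\alpha_{xy}})$. There are matrices $U_x\in SU(2)$ such that $\|U_x-E_{xy}U_y\|\le C\rho/\ell(x)^2$ for all neighbors $x,y$.
\end{enumerate}
\end{lmm}
\begin{proof}
On tangent planes, $g_x$ and $\Pi_{xy}$ act as parallel transport. By the Gauss--Bonnet theorem, $a_{xy}$ is, modulo $2\pi$, the signed area of the geodesic triangle with vertices $\nn,u_y,u_x$. For $|x|\ge10\rho$, \eqref{uder} gives
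\begin{equation}\label{afar}
|a_{xy}|\le C\rho^2/\ell(x)^3.
\end{equation}
For $|x|\le10\rho$ we have $|a_{xy}|\le C/(1+|x-\rho\zeta|)$. This is trivial if $|x-\rho\zeta|\le2$. Otherwise the triangle lies between the meridians through $u_x$ and $u_y$, which make an angle of at most $C/|x-\rho\zeta|$. Summing these bounds proves (a), since $\rho^4/L_1^4\le C\beta^{-0.08}$.

The sum of $a$ around a face is, modulo $2\pi$, the signed area of the geodesic quadrilateral spanned by the four values of $u$. This is $O(\rho^2/\ell^4)$. Where the truncation acts, $a$ is small, so no multiple of $2\pi$ is involved. The variation of the cutoff adds a term of order $|a|/L_1$, which is again $O(\rho^2/\ell^4)$ by \eqref{afar}. Thus $|B_f|\le C\rho^2/\ell^4$, which proves (b).

Let $p_x,p'_x\in\cc$ be the horizontal parts of the images under $g_x^{-1}$ of the first two coordinate vectors of $\rr^3$. Then $|p_x|^2+|p'_x|^2=1+(u_x\cdot\nn)^2\ge1$. By \eqref{factor}, \eqref{uder} and \eqref{afar},
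\[
|p_x-e^{i\alpha_{xy}}p_y|+|p'_x-e^{i\alpha_{xy}}p'_y|\le C\rho/\ell(x)^2.
\]
Hence (c) holds with
\[
U_x:=\frac1{\sqrt{|p_x|^2+|p'_x|^2}}\begin{pmatrix}p_x&p'_x\\-\overline{p'_x}&\overline{p_x}\end{pmatrix}.\qedhere
\]
\end{proof}

\section{The Gaussian integral}\label{gausssec}
In this section, $u$ and $\alpha$ are as in Section~\ref{connsec}.

\subsection{Magnetic Laplacians}
Functions $\phi:\Lambda\to\cc$ are extended by zero. For a $1$-form $\omega$, define a positive Hermitian matrix $D_\omega$ by
\[
\ip{\phi,D_\omega\phi}:=\sum_{xy}|\phi_x-e^{i\omega_{xy}}\phi_y|^2.
\]
Thus $D:=D_0$ is the Dirichlet Laplacian. For any complex field $\phi$, put
\begin{equation}\label{xidef}
\Xi_\omega(\phi):=\sum_{xy}\re\bigl[(e^{i\omega_{xy}}-1)\overline{\phi_x}\phi_y\bigr].
\end{equation}
For fields on $\Lambda$, this equals $\frac12\ip{\phi,(D-D_\omega)\phi}$. For a positive Hermitian matrix $A$, let $\gamma_A$ be the Gaussian measure on $\cc^\Lambda$ with density proportional to $e^{-\ip{\phi,A\phi}/2}$. Its covariance is $2A^{-1}$, and its normalizing constant is proportional to $1/\det A$. Let $\gamma:=\gamma_D$.

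Let $V\ge0$ be a function on $\Lambda$. For a nearest-neighbor walk $w=(w_0,\dots,w_n)$, let $\omega(w)$ be the sum of $\omega$ along $w$, and let $\pi_V(w):=\prod_{j=1}^n(4+V(w_j))^{-1}$. Expanding in the off-diagonal part gives the usual formulas
\begin{align}
(D_\omega+V)^{-1}(x,y)&=\frac1{4+V(x)}\sum_{w:x\to y}\pi_V(w)e^{i\omega(w)},\label{walk1}\\
\log\frac{\det(D_\omega+V)}{\det(D+V)}&=\sum_{n\ge1}\frac1n\sum_{\substack{w\text{ closed}\\\text{of length }n}}\pi_V(w)(1-\cos\omega(w)),\label{walk2}
\end{align}
where the walks stay in $\Lambda$. In particular, we have the diamagnetic inequalities (see~\cite{bfs79})
\begin{equation}\label{dia}
|(D_\omega+V)^{-1}(x,y)|\le(D+V)^{-1}(x,y),\qquad\det D_\omega\ge\det D.
\end{equation}

Put
\[
\kappa:=\rho^{-2},\qquad M:=\kappa1_{\Lambda_\rho},\qquad\theta:=\kappa|\Lambda_\rho|\in[4,9].
\]
We need some standard estimates for planar random walk; see~\cite{lawlerlimic}. First,
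\begin{equation}\label{green1}
D^{-1}(x,y)\le C\log\beta,\qquad\sum_y(D+2\kappa)^{-1}(x,y)^2\le C\rho^2.
\end{equation}
The second bound follows by comparison with $\zz^2$ and Parseval's identity. Next, since $\Lambda_{L_1}$ is at distance more than $\rho$ from the boundary of $\Lambda$,
\begin{equation}\label{green2}
(D+2\kappa)^{-1}(x,x)\ge\frac1{2\pi}\log\rho-C\qquad(x\in\Lambda_{L_1}).
\end{equation}
Lastly, let $\psi^x:=1_{\{x\}}-1_{\Lambda_\rho}/|\Lambda_\rho|$ for $x\in\Lambda$. The effective resistance in $\zz^2$ is $r(x,y)=\pi^{-1}\log(1+|x-y|)+O(1)$. Since $\psi^x$ has sum zero, comparison with $\zz^2$ gives
\begin{equation}\label{green3}
\begin{split}
\ip{\psi^x,D^{-1}\psi^x}&\le-\frac12\sum_{y,z}\psi^x(y)\psi^x(z)r(y,z)\\
&\le\frac1{2\pi}\log\rho+\frac1\pi\log\frac{\ell(x)}\rho+C.
\end{split}
\end{equation}

\subsection{The flux through a closed walk}
Let
\[
J_n:=4^{-n}\sum_w(1-\cos\alpha(w)),
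\]
where the sum is over all closed walks of length $n$ in $\zz^2$, with arbitrary starting point.

\begin{lmm}\label{fluxlmm}
$J_n\le Cn/\rho^2$.
\end{lmm}
\begin{proof}
We may assume that $n\ge2$ is even. There are at most $C4^n/n$ closed walks of length $n$ from the origin. Let $w=((X_j,Y_j))_{0\le j\le n}$ be a uniformly chosen one, and let $I(f)$ be its winding number around the face $f$. We label faces by their lower left corners. Modulo $2\pi$, $\alpha(w+x)=\sum_fB_{f+x}I(f)$. By the bound $1-\cos t\le t^2$, Parseval's identity and Lemma~\ref{connlmm}(b), it suffices to show that
\begin{equation}\label{windbd}
\ee|\hat I(k)|^2\le Cn^2\quad\text{for }k\in[-\pi,\pi]^2,\qquad\text{where }\hat I(k):=\sum_fI(f)e^{ik\cdot f}.
\end{equation}

By symmetry, assume that $|k_2|\le|k_1|$. For $j=1,2$, define $h_j:\zz\to\cc$ by $h_j(0)=0$ and $h_j(t+1)-h_j(t)=e^{ik_jt}$. The discrete Green formula gives
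\[
\hat I(k)=\sum_{j=0}^{n-1}h_1(X_j)\bigl(h_2(Y_{j+1})-h_2(Y_j)\bigr).
\]
The last factor is $e^{ik_2Y_j}(Y_{j+1}-Y_j)+O(|k_2|)$, and $|h_1(t)|\le\min\{|t|,\pi/|k_1|\}$. Therefore
\[
\hat I(k)=\sum_{j=0}^{n-1}h_1(X_j)e^{ik_2Y_j}(Y_{j+1}-Y_j)+O(n).
\]
Condition on the whole sequence $(X_j)$. The vertical steps then form a uniform $\pm1$ bridge of some length $n'\le n$. If this bridge is at height $y_i$ after $i<n'$ steps, its next step has conditional mean $-y_i/(n'-i)$, and $\ee y_i^2\le n'-i$. Splitting each step into its conditional mean and a martingale difference, we see that the conditional $L^2$ norm of the last sum is at most
\[
\max_j|X_j|\,\Bigl(\sqrt{n'}+\sum_{i<n'}(n'-i)^{-1/2}\Bigr)\le3\sqrt n\,\max_j|X_j|.
\]
The horizontal steps also form a bridge, so $\ee\max_jX_j^2\le Cn$. This proves \eqref{windbd}.
\end{proof}

\subsection{Two determinant estimates}
The first estimate says that the magnetic field costs only a constant factor. Its proof uses the fact that a line bundle becomes trivial when it is added to its conjugate. This is the content of Lemma~\ref{connlmm}(c).

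\begin{lmm}\label{detlmm1}
$\det(D_\alpha+M)\le C\det(D+M)$.
\end{lmm}
\begin{proof}
By \eqref{walk2} and Lemma~\ref{fluxlmm},
\[
\log\frac{\det(D_\alpha+M+\kappa)}{\det(D+M+\kappa)}\le\sum_{n\ge1}\frac{J_n}{n(1+\kappa/4)^n}\le C.
\]
So it is enough to prove that $\Phi(D_\alpha+M)-\Phi(D+M)\le C$, where
\[
\Phi(A):=\log\det A-\log\det(A+\kappa).
\]
The function $t\mapsto\log t-\log(t+\kappa)$ is concave. Hence $\Phi$ is concave on positive Hermitian matrices, and
\begin{equation}\label{klein}
\Phi(A')-\Phi(A)\le\tr\bigl[(A^{-1}-(A+\kappa)^{-1})(A'-A)\bigr].
\end{equation}
We apply this to $\cc^2$-valued functions on $\Lambda$. Let $U$ be multiplication by the matrices $U_x$, and take
\[
A:=(D+M)\oplus(D+M),\qquad A':=U^*\bigl((D_\alpha+M)\oplus(D_{-\alpha}+M)\bigr)U.
\]
Since $D_{-\alpha}$ is the complex conjugate of $D_\alpha$, the left side of \eqref{klein} is twice the quantity that we want to bound. The only nonzero blocks of $A'-A$ are $1-U_x^*E_{xy}U_y$, for neighbors $x$ and $y$. The real part of the trace of this block is half the squared Hilbert--Schmidt norm of $U_x-E_{xy}U_y$. The matrix
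\[
\Gamma:=(D+M)^{-1}-(D+M+\kappa)^{-1}
\]
is real and positive, so $2|\Gamma(x,y)|\le\Gamma(x,x)+\Gamma(y,y)$. By Lemma~\ref{connlmm}(c), the right side of \eqref{klein} is therefore at most
\begin{equation}\label{gammasum}
C\sum_{x\in\Lambda}\Gamma(x,x)\,\rho^2\ell(x)^{-4}.
\end{equation}

For a real function $f$ on $\Lambda$, let $f_*$ be its average over $\Lambda_\rho$. Then $f(x)=\ip{\psi^x,f}+f_*$ and $\ip{f,Mf}\ge\theta f_*^2$. Consequently,
\[
(D+M)^{-1}(x,x)=\sup_f\bigl(2f(x)-\ip{f,(D+M)f}\bigr)\le\ip{\psi^x,D^{-1}\psi^x}+\theta^{-1}.
\]
Since $M\le\kappa$, \eqref{green2} and \eqref{green3} now give $\Gamma(x,x)\le C+\log(\ell(x)/\rho)$ on $\Lambda_{L_1}$. This part of \eqref{gammasum} is bounded. By \eqref{green1}, the remaining part is at most $C\rho^2L_1^{-2}\log\beta$, which is also bounded.
\end{proof}

\begin{lmm}\label{detlmm2}
$\det D/\det(D+M)\ge c\rho^{-\theta/(2\pi)}/\log\beta$.
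\end{lmm}
\begin{proof}
With $\phi_*$ denoting the average of $\phi$ over $\Lambda_\rho$, the ratio equals
\[
\gamma\Bigl(e^{-\theta|\phi_*|^2/2}\exp\Bigl(-\frac\kappa2\sum_{x\in\Lambda_\rho}|\phi_x-\phi_*|^2\Bigr)\Bigr).
\]
By \eqref{green1}, the first factor has expected value at least $c/\log\beta$. Weighting $\gamma$ by this factor gives a centered Gaussian measure with smaller covariance. Under that measure, \eqref{green3} shows that $\ee|\phi_x-\phi_*|^2\le\pi^{-1}\log\rho+C$ for $x\in\Lambda_\rho$. Jensen's inequality completes the proof.
\end{proof}

\subsection{The weight of the fluctuations}
For $x\in\Lambda_{L_1}$, let $v_x:=\frac14\sum_{y\sim x}\epsilon_{xy}$, and let $v_x:=0$ elsewhere. By \eqref{uder} and Lemma~\ref{energylmm},
\begin{equation}\label{vsum}
0\le v_x\le C\kappa,\qquad\sum_xv_x=2\pi+O(\rho^{-2}+\beta^{-0.04}).
\end{equation}
Define
\[
W(\phi):=\exp\Bigl(\Xi_\alpha(\phi)+\sum_xv_x|\phi_x|^2\Bigr).
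\]
Suppose that we are also given finitely many functions $f_j:\Lambda_\rho\to\cc$ and numbers $r_j\ge\|f_j\|_\rho$ with $\sum_je^{-\beta r_j^2/8}\le1/10$. Let $\mc E$ be the set of fields such that
\begin{equation}\label{edef}
\max_{x\in\Lambda_{L_1}}|\phi_x|\le\log^2\beta,\qquad|\ip{f_j,\phi}_\rho|\le\tfrac14\sqrt\beta\,r_j^2\ \text{ for all }j.
\end{equation}
Finally, let
\begin{equation}\label{fdef}
F:=W\,1_{\mc E}\,1_{\{\log W\le\log^6\beta\}}.
\end{equation}
This function depends only on the field in $\Lambda_{L_1}$, and is unchanged when $\phi$ is multiplied by a constant of modulus one.

\begin{prop}\label{gaussprop}
$\gamma(F)\ge c\rho^2/\log\beta$.
\end{prop}
\begin{proof}
Let $\nu:=\gamma_{D_\alpha+M}$. Put $t_x:=v_x+M(x)/2$ and $S:=\sum_xt_x|\phi_x|^2$. By Lemmas~\ref{detlmm1} and~\ref{detlmm2},
\begin{equation}\label{tilt}
\gamma(W1_{\mc E})=\frac{\det D}{\det(D_\alpha+M)}\,\nu(e^S1_{\mc E})\ge\frac{c\rho^{-\theta/(2\pi)}}{\log\beta}\,\nu(e^S1_{\mc E}).
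\end{equation}

By \eqref{dia} and \eqref{green1}, $\nu(|\phi_x|^2)\le C\log\beta$. So the first condition in \eqref{edef} fails with $\nu$-probability at most $1/10$. Since $D_\alpha+M\ge M$, the complex Gaussian variable $\ip{f_j,\phi}_\rho$ has second absolute moment at most $2\|f_j\|_\rho^2/\theta\le r_j^2/2$. It therefore violates \eqref{edef} with probability at most $e^{-\beta r_j^2/8}$. Thus $\nu(\mc E)\ge8/10$.

Next let $\nu':=\gamma_{D_\alpha+2\kappa}$. By \eqref{walk1} and the bound $t_x\le C\kappa$,
\[
\nu'(S)\ge2\sum_xt_x(D+2\kappa)^{-1}(x,x)-C\kappa\sum_{n\ge1}\frac{J_n}{(1+\kappa/2)^n}.
\]
The last term is bounded, by Lemma~\ref{fluxlmm}. So \eqref{green2} and \eqref{vsum} give
\[
\nu'(S)\ge\Bigl(2+\frac\theta{2\pi}\Bigr)\log\rho-C.
\]
By Wick's formula, \eqref{dia} and \eqref{green1}, the variance of $S$ under $\nu'$ is
\[
4\sum_{x,y}t_xt_y|(D_\alpha+2\kappa)^{-1}(x,y)|^2\le C.
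\]
Chebyshev's inequality gives a constant $C_1$ such that the set
\[
\bigl\{S\le(2+\theta/(2\pi))\log\rho-C_1\bigr\}
\]
has $\nu'$-probability at most $1/10$. This set is convex and symmetric, and $\nu$ has larger covariance than $\nu'$. By Anderson's inequality~\cite{anderson55}, its $\nu$-probability is also at most $1/10$. Now \eqref{tilt} shows that $\gamma(W1_{\mc E})\ge c\rho^2/\log\beta$.

It remains to insert the last indicator in \eqref{fdef}. Since
\[
|2(e^{it}-1)-(e^{2it}-1)|\le t^2,
\]
Lemma~\ref{connlmm}(a) shows that $W^2\le\exp(\Xi_{2\alpha}+C\log^5\beta)$ on $\mc E$. By \eqref{dia}, $\gamma(e^{\Xi_{2\alpha}})\le1$. Therefore
\[
\gamma(W1_{\mc E})-\gamma(F)\le\exp(C\log^5\beta-\log^6\beta),
\]
which is negligible.
\end{proof}

\section{Comparison with the Gaussian field}\label{compsec}
In this section and the next, $\sigma$ denotes a configuration with law $\mu$, and
\[
\phi_x:=\sqrt\beta\,(\sigma_x^1+i\sigma_x^2).
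\]
An event will be called invariant if it is preserved when one element of $SO(3)$ is applied to all the spins. Conditional probabilities given the spins outside a box are always those given by the Gibbs formula, so they respect this symmetry.

Local convergence of the transverse fluctuations to a Gaussian free field was proved by Aru, Garban and Sep\'ulveda~\cite{ags25}. The combination of infrared bounds and integration by parts appears in the low temperature expansion of Giuliani and Ott~\cite{go25}. We need a one-sided comparison on a growing box, with an error small enough to be multiplied by $\|F\|_\infty$.

\subsection{Two a priori estimates}
Let $\mc O$ be the event that $|\sigma_x-\sigma_y|\le K\beta^{-1/2}$ for all $x,y\in\Lambda_{5L}$.

\begin{lmm}\label{osclmm}
$\mu(\mc O^c)\le e^{-2K}$.
\end{lmm}
\begin{proof}
The Gaussian domination bound of Fr\"ohlich, Simon and Spencer~\cite{fss76} states that for each component $i$ and each real $f$ with sum zero on the even torus,
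\[
\mu(e^{\ip{f,\sigma^i}})\le\exp\bigl(\ip{f,(-\Delta)^{-1}f}/(2\beta)\bigr).
\]
The effective resistance between two points of $\Lambda_{5L}$ is at most $C\log\beta$. So each pair violates the condition with probability at most $6e^{-cK^2/\log\beta}$. There are at most $C\beta^8$ pairs.
\end{proof}

The next lemma allows us to replace $a$ by $\alpha$. Here $\Xi$ is defined by \eqref{xidef}, with the sum taken over the edges of the torus.

\begin{lmm}\label{taillmm}
Let $\mc N$ be the event that $|\phi_x|\le2K$ on $\Lambda_{5L}$. Then
\[
\mu(\mc N\cap\{\Xi_a<\Xi_\alpha-1\})\le e^{-K}.
\]
\end{lmm}
\begin{proof}
First note that $\mu(e^{\Xi_\omega})\le1$ for every $1$-form $\omega$. Indeed, given the third components of the spins, the arguments of the $\phi_x$ form an $XY$ model with couplings $|\phi_x||\phi_y|\ge0$. The conditional expectation of $e^{\Xi_\omega}$ is the ratio of its partition functions with and without the phases $\omega$. The function $e^{J\cos t}$ has nonnegative Fourier coefficients for $J\ge0$, so expanding each edge factor shows that this ratio is at most $1$.

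Let $\omega:=a-\alpha$, $Y:=\sum_{xy}\omega_{xy}\re(i\overline{\phi_x}\phi_y)$ and $t:=\beta^{0.03}$. On $\mc N$, Taylor expansion and Lemma~\ref{connlmm}(a) give
\[
|\Xi_a-\Xi_\alpha-Y|\le CK^2\beta^{-0.08}\le\tfrac12,\qquad|\Xi_{-t\omega}+tY|\le Ct^2K^2\beta^{-0.08}\le1.
\]
Thus $\Xi_{-t\omega}\ge t/2-1$ on the event in the statement. By Markov's inequality, its probability is at most $e^{1-t/2}\le e^{-K}$.
\end{proof}

\subsection{The quartic term}
Let $\partial\Lambda$ be the outer boundary of $\Lambda$. Let $h:\Lambda\cup\partial\Lambda\to\cc$ be harmonic in $\Lambda$, with $|h|\le3K$. Let $\gamma^h$ be the translate of $\gamma$ by $h$. It is the law of a Gaussian free field with boundary values $h$. Define
\[
P(\phi):=\frac1{8\beta}\sum_{xy}(|\phi_x|^2-|\phi_y|^2)^2-\frac1{2\beta}\sum_{x\in\Lambda}|\phi_x|^2,
\]
where the first sum is over the edges that meet $\Lambda$. This will be the leading correction to the Gaussian action. Each of the two sums has large fluctuations, but these cancel.

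\begin{lmm}\label{quarticlmm}
For all $t\ge1$,
\[
\gamma^h\bigl(|P-\gamma^h(P)|\ge t\bigr)\le C\exp(-c\beta^{0.195}\sqrt t\,).
\]
\end{lmm}
\begin{proof}
Regard $\phi_x$ as a vector in $\rr^2$. Direct differentiation gives
\[
2\beta\,\frac{\partial P}{\partial\phi_x}=\phi_x\sum_{y\sim x}(|\phi_x|^2-|\phi_y|^2)-2\phi_x=X_x+\sum_{y\sim x}Y_{xy},
\]
where
\[
X_x:=|\phi_x|^2\sum_{y\sim x}(\phi_x-\phi_y)-2\phi_x,\qquad Y_{xy}:=|\phi_x|^2\phi_y-|\phi_y|^2\phi_x.
\]
All of these variables have second moments at most $CK^6$. By Gaussian integration by parts, $X_x$ has conditional mean zero given $(\phi_z)_{z\ne x}$. Hence $X_x$ and $X_y$ are orthogonal unless $|x-y|\le1$, and \eqref{green1} gives
\[
\gamma^h(\ip{X,D^{-1}X})\le C|\Lambda|K^6\log\beta.
\]
Since $Y_{xy}$ is antisymmetric, its divergence $Y'_x:=\sum_{y\sim x}Y_{xy}$ satisfies
\[
\ip{Y',D^{-1}Y'}\le\sum_{xy}|Y_{xy}|^2.
\]
By the Gaussian Poincar\'e inequality, the variance of $P$ is therefore at most
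\[
\gamma^h(\ip{\nabla P,D^{-1}\nabla P})\le C\beta^{-2}|\Lambda|K^6\log\beta\le\beta^{-0.78}.
\]
A polynomial of degree four in Gaussian variables deviates from its mean by $r$ standard deviations with probability at most $Ce^{-c\sqrt r}$~\cite[Theorem 6.7]{janson97}. This proves the lemma.
\end{proof}

\subsection{The comparison inequality}
\begin{prop}\label{compprop}
Let $F\ge0$ be a bounded measurable function of $(\phi_x)_{x\in\Lambda_{L_1}}$. Let $\mc G$ be an invariant event determined by the spins outside $\Lambda$, with $\mu(\mc G)\ge\beta^{-2}$. Then
\[
\mu\bigl(F\,1_{\mc G}\,1_{\{\sigma_0^3>0\}}\bigr)\ge\frac{c\log\beta}{\beta}\,\mu(\mc G)\gamma(F)-e^{-K}\|F\|_\infty.
\]
\end{prop}
\begin{proof}
Let $\mu'$ denote conditional expectation given the spins outside $\Lambda$. The event $\mc A:=\{\mu'(\mc O)\ge1/2\}$ is invariant, and $\mu(\mc A^c)\le2e^{-2K}$ by Lemma~\ref{osclmm}. Let $\bar\sigma$ be the average of the spins on $\partial\Lambda$ with respect to harmonic measure from the origin. On $\mc A$, all spins on $\partial\Lambda$ are within $K\beta^{-1/2}$ of $\bar\sigma$, and in particular $\bar\sigma\ne0$. Let
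\[
\mc B:=\mc G\cap\mc A\cap\Bigl\{\bigl|\bar\sigma/|\bar\sigma|-\nn\bigr|^2\le\beta^{-1}\log\beta\Bigr\}.
\]
Given $\mc G\cap\mc A$, the direction of $\bar\sigma$ is uniform. Hence
\begin{equation}\label{bprob}
\mu(\mc B)=\frac{\log\beta}{4\beta}\,\mu(\mc G\cap\mc A)\ge\frac{\log\beta}{8\beta}\,\mu(\mc G).
\end{equation}

Fix an outside configuration in $\mc B$. The boundary spins are within $3K\beta^{-1/2}$ of $\nn$. Let $h$ be the harmonic extension of the boundary values of $\phi$. Then $|h|\le3K$ and $|h(0)|^2\le\log\beta$. Let $\Omega$ be the set of fields with $|\phi_x|\le4K$ on $\Lambda$. On $\mc O$, the field belongs to $\Omega$ and the spins in $\Lambda$ are in the upper hemisphere. So these two conditions hold with $\mu'$-probability at least $1/2$. Given that they hold, the density of $\phi$ with respect to $\gamma^h$ is proportional to
\[
1_\Omega\exp\Bigl(-\frac\beta2\sum_{xy}(\tau_x-\tau_y)^2-\sum_{x\in\Lambda}\log\tau_x\Bigr),\qquad\tau_x:=\sqrt{1-|\phi_x|^2/\beta}.
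\]
On $\Omega$, the exponent is $-P+O(|\Lambda|K^6\beta^{-2})=-P+O(1)$.

Put $P_0:=P-\gamma^h(P)$. On $\Omega$ we have $|P_0|\le C|\Lambda|K^4/\beta\le\beta^{0.21}$. For $t\le\beta^{0.21}$, $\beta^{0.195}\sqrt t\ge\beta^{0.09}t$. Thus Lemma~\ref{quarticlmm} gives
\[
\gamma^h(1_\Omega e^{-P_0})\le e+C\int_1^{\beta^{0.21}}e^{t-c\beta^{0.09}t}\,dt\le C.
\]
The same lemma and a Gaussian tail bound show that $\Omega\cap\{|P_0|\le1\}$ has $\gamma^h$-probability at least $1-e^{-K}$. Therefore, on $\mc B$,
\begin{equation}\label{condbd}
\mu'\bigl(F1_{\{\sigma_0^3>0\}}\bigr)\ge c\,\gamma^h(F1_\Omega e^{-P_0})\ge c\,\gamma^h(F)-e^{-K}\|F\|_\infty.
\end{equation}

It remains to remove $h$. Let $k_1$ be a function that equals $1$ on $\Lambda_{L_1}$, vanishes outside $\Lambda$, and interpolates logarithmically. Then $\ip{k_1,Dk_1}\le C/\log\beta$. Let $k_2$ equal $1$ on $\Lambda_{L_1}$, vanish outside $\Lambda_{2L_1}$, and interpolate linearly. Define
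\[
\tilde h:=h(0)k_1+(h-h(0))k_2.
\]
This function agrees with $h$ on $\Lambda_{L_1}$. The gradient of the harmonic function $h$ is at most $CK/L_2$ near $\Lambda_{2L_1}$, so
\[
\ip{\tilde h,D\tilde h}\le C+CK^2L_1^2/L_2^2\le C.
\]
Shifting the Gaussian integral, we get
\[
\frac{\gamma^h(F)+\gamma^{-h}(F)}2=e^{-\ip{\tilde h,D\tilde h}/2}\,\gamma\bigl(F\cosh\re\ip{\tilde h,D\phi}\bigr)\ge c\,\gamma(F).
\]
The rotation $Z_\pi$ preserves $\mu$ and $\mc B$, and changes $h$ to $-h$. So the result follows by integrating \eqref{condbd} over $\mc B$ and using \eqref{bprob}.
\end{proof}

\section{The probability of an instanton}\label{onesec}
For $u\in\mc U_\rho$, let $\mc I_u$ be the set of configurations $s$ such that
\begin{gather*}
|s_x-u_x|\le2K\beta^{-1/2}\quad\text{for all }x\in\Lambda_{5L},\\
\|s-u\|_\rho<\|s-u'\|_\rho\quad\text{for all }u'\in\mc U_\rho\setminus\{u\}.
\end{gather*}
The second condition makes these events disjoint.

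\begin{prop}\label{oneprop}
Let $\mc G$ be an invariant event determined by the spins outside $\Lambda_L$, with $\mu(\mc G)\ge\beta^{-2}$. Then for every $u\in\mc U_\rho$,
\[
\mu(\mc I_u\cap\mc G)\ge\frac{c\rho^2}{\beta}\,e^{-\beta H(u)}\mu(\mc G).
\]
\end{prop}
\begin{proof}
By rotating the whole family $\mc U_\rho$, we may assume that $u$ has the form \eqref{udef}. Let $u^{(j)}$ be the other members of the family. Put $r_j:=\|u^{(j)}-u\|_\rho$, and let $f_j(x)$ be the horizontal part of $g_x^{-1}(u^{(j)}_x-u_x)$. By Lemma~\ref{codelmm}, these data are admissible in \eqref{edef}, and $r_j\ge\beta^{-1/2}$. Let $F$ be the function \eqref{fdef}, and let
\[
\mc D:=\mc G\cap\mc O\cap\{\sigma_0^3>0\}\cap\{F(\phi)>0\}.
\]

We first check that if $\sigma\in\mc D$, then $s:=g\sigma=(g_x\sigma_x)_x$ belongs to $\mc I_u\cap\mc G$. It belongs to $\mc G$ because $g_x$ is the identity outside $\Lambda_L$. Since $|\phi_0|\le\log^2\beta$, $\sigma_0^3>0$ and $\mc O$ holds, we have
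\[
|s_x-u_x|=|\sigma_x-\nn|\le2K\beta^{-1/2}\qquad(x\in\Lambda_{5L}).
\]
In particular, $\mc D\subseteq\mc N$, and $1-\sigma_x^3\le2K^2/\beta$ on $\Lambda_{5L}$. Separating the horizontal and vertical parts and using \eqref{edef}, we get
\[
\ip{s-u,\,u^{(j)}-u}_\rho\le\frac{r_j^2}4+\frac{2K^2r_j}\beta<\frac{r_j^2}2.
\]
This is equivalent to $\|s-u\|_\rho<\|s-u^{(j)}\|_\rho$, so $s\in\mc I_u$.

The map $\sigma\mapsto g\sigma$ preserves the product of uniform measures. Thus
\begin{equation}\label{change}
\mu(\mc I_u\cap\mc G)\ge\mu\bigl(1_{\mc D}\,e^{\beta H(\sigma)-\beta H(g\sigma)}\bigr).
\end{equation}
Both $\mu$ and $\mc D$ are preserved by the global rotations $Z_t$. By Jensen's inequality, \eqref{change} remains true if the exponent is replaced by its average over these rotations. Since $T_{xy}$ is a rotation about a horizontal axis through an angle with cosine $1-\epsilon_{xy}$,
\[
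\frac1{2\pi}\int_0^{2\pi}Z_{-t}T_{xy}Z_t\,dt=1-\epsilon_{xy}\Sigma,\qquad\Sigma:=\mathrm{diag}(\tfrac12,\tfrac12,1).
\]
So by \eqref{factor}, the average of $(g\sigma)_x\cdot(g\sigma)_y$ is
\[
\sigma_x\cdot Z_{a_{xy}}\sigma_y-\epsilon_{xy}\,\sigma_x\cdot\Sigma Z_{a_{xy}}\sigma_y.
\]
The matrix $\Sigma$ is positive and commutes with $Z_t$. Therefore
\[
\sigma_x\cdot\Sigma Z_{a_{xy}}\sigma_y\le\frac{\sigma_x\cdot\Sigma\sigma_x+\sigma_y\cdot\Sigma\sigma_y}2=1-\frac{|\phi_x|^2+|\phi_y|^2}{4\beta}.
\]
Also, $\beta\sum_{xy}\sigma_x\cdot(Z_{a_{xy}}-1)\sigma_y=\Xi_a$. Summing over the edges, we find that the averaged exponent is at least
\[
-\beta H(u)+\Xi_a+\sum_xv_x|\phi_x|^2.
\]
On $\mc D$ we have $F=W$. It follows that
\[
\mu(\mc I_u\cap\mc G)\ge e^{-\beta H(u)-1}\,\mu\bigl(F\,1_{\mc D}\,1_{\{\Xi_a\ge\Xi_\alpha-1\}}\bigr).
\]
By Lemmas~\ref{osclmm} and~\ref{taillmm} and Propositions~\ref{compprop} and~\ref{gaussprop}, the last expected value is at least
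\[
\mu\bigl(F1_{\mc G}1_{\{\sigma_0^3>0\}}\bigr)-2e^{-K}\|F\|_\infty\ge\frac{c\rho^2}\beta\,\mu(\mc G)-3\exp(\log^6\beta-K).
\]
The error is negligible, because $\mu(\mc G)\ge\beta^{-2}$ and $K$ is a power of $\beta$.
\end{proof}

\section{Proof of the main result}\label{proofsec}
We now divide the torus into cells and condition on the spins between them, so that the cells contribute independently to the charge. Conditioning of this kind, which makes local topological defects independent, was used by Chatterjee~\cite{chatterjee20} to compute Wilson loop expectations.

Let $A$ be a large universal integer. Choose $\rho_1\ge\rho_0$, depending only on $\delta$, such that profiles of size at least $\rho_1R$ are $(\delta/R)$-Lipschitz. Let $\mc P$ be the set of powers of $A$ in $[\rho_1R,\beta^{0.56}]$. Since $R\le\beta^{0.55}$,
\begin{equation}\label{scales}
|\mc P|\ge c\log\beta,\qquad\min\mc P\le CR.
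\end{equation}
Let $\mc W$ be the family of maps $u(\cdot-z)$, where
\[
\rho\in\mc P,\qquad u\in\mc U_\rho,\qquad z\in\Lambda_L\cap A\rho\zz^2.
\]
Each of them is constant outside $[-2L,2L]^2$. Let $\mc I$ be the event that on $\Lambda_{4L}$, the configuration is uniformly within $\delta/3$ of a rotation of a member of $\mc W$. Let $\mc V$ be the event that on $\Lambda_{4L}$, it is uniformly within $\delta/3$ of a constant unit vector. Both events are invariant.

\begin{lmm}\label{chargelmm}
If $s\in\mc I$ and $s'\in\mc V$ agree outside $\Lambda_{3L}$, then $|Q(s)-Q(s')|=1$.
\end{lmm}
\begin{proof}
Let $u$ be the map to which $s$ is close, and let $u_\infty$ be its value outside $[-2L,2L]^2$. Since $s=s'$ on $\Lambda_{4L}\setminus\Lambda_{3L}$, the configuration $s'$ is within $\delta$ of $u_\infty$ on $\Lambda_{4L}$. In both configurations, replace all spins outside $\Lambda_{4L}$ by $u_\infty$. By property (i) and the inequality $2R<L$, this does not change $Q(s)-Q(s')$. By property (ii), the new charges are $\deg u=\pm1$ and $0$.
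\end{proof}

In the next lemma, $\mu'$ denotes conditional probability given the spins outside $\Lambda_{3L}$.

\begin{lmm}\label{celllmm}
There is a constant $c_1>0$ such that, with
\[
p':=c_1L^2m^2\bigl(e^{c_1\beta/R^2}+\log\beta\bigr),
\]
the inequalities $\mu'(\mc I)\ge p'$ and $\mu'(\mc V)\ge1/2$ both hold with probability at least $1-2\beta^{-2}$.
\end{lmm}
\begin{proof}
To each member $u(\cdot-z)$ of $\mc W$, attach the translate by $z$ of the event $\mc I_u$. All of these events are contained in $\mc I$. We claim that they are disjoint. This is clear for two members with the same $\rho$ and $z$. Consider two members with $(\rho,z)\ne(\rho',z')$ and $\rho\le\rho'$. On $z+\Lambda_\rho$, the first has oscillation at least a universal constant. By \eqref{uder}, the second has oscillation at most $C/A$, because either $\rho'\ge A\rho$, or $\rho'=\rho$ and $|z-z'|\ge A\rho$. If $A$ is large, no configuration is within $2K\beta^{-1/2}$ of both on this set. This proves the claim.

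Let $\mc G$ be any invariant event determined by the spins outside $\Lambda_{3L}$, with $\mu(\mc G)\ge\beta^{-2}$. There are at least $cL^2/\rho^2$ choices of $z$ for each $\rho$. By translation invariance, Proposition~\ref{oneprop}, and Lemmas~\ref{energylmm} and~\ref{codelmm},
\[
\frac{\mu(\mc I\cap\mc G)}{\mu(\mc G)}\ge c\sum_{\rho\in\mc P}\frac{L^2}{\rho^2}\cdot\beta^3\cdot\frac{\rho^2}\beta\,e^{-4\pi\beta+c\beta/\rho^2}=cL^2m^2\sum_{\rho\in\mc P}e^{c\beta/\rho^2}.
\]
By \eqref{scales}, the right side is at least $2p'$ if $c_1$ is small enough. The invariant event $\{\mu'(\mc I)<p'\}$ cannot satisfy this inequality, so its probability is less than $\beta^{-2}$. Lastly, $\mc O\subseteq\mc V$. By Lemma~\ref{osclmm} and Markov's inequality, $\mu'(\mc V)<1/2$ with probability at most $2e^{-2K}\le\beta^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Place $n\ge cN^2/L^2$ disjoint translates of $\Lambda_{4L}$ in the torus. Call the concentric translates of $\Lambda_{3L}$ cells, and condition on all spins outside the cells. The configurations in the cells are then independent. Each $q_x$ depends on at most one cell, so $Q$ is a constant plus a sum $Q_1+\dots+Q_n$ of independent variables, where $Q_j$ depends only on the spins in cell $j$.

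Call a cell good if the two inequalities of Lemma~\ref{celllmm} hold for it. This property is determined by the conditioning. If cell $j$ is good, then by Lemma~\ref{chargelmm} there are two numbers at distance $1$ that $Q_j$ takes with conditional probabilities at least $p'$ and $1/2$. In particular, $p'\le1/2$, and the conditional variance of $Q_j$ is at least $p'/2$. Each cell is good with probability at least $1/2$. Therefore
\[
\var(Q)\ge np'/4,
\]
which proves \eqref{mainbd}.

By Markov's inequality, at least half of the cells are good, except on an event of probability at most $4\beta^{-2}\le1/\beta$. For a good cell, every interval of length $1/2$ has conditional probability at most $1-p'$ under the law of $Q_j$. The Kolmogorov--Rogozin inequality~\cite{esseen66} says that a sum of independent variables, $n/2$ of which have this property, takes any given value with probability at most $C/\sqrt{np'}$. This proves \eqref{anticonc}.
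\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $t_n:=b^{-n}$, and let $\xi_n$ be the correlation length at $\beta_n$. We claim that $t_n\xi_n$ is bounded away from zero. By the first Griffiths inequality, $G_{\beta_n}\ge0$. With $S_n:=\sum_xG_{\beta_n}(x)$, the Cauchy--Schwarz inequality gives $\sum_x|x|G_{\beta_n}(x)\le2S_n\xi_n$. So the covariance of the first components of the fields smeared with test functions $f$ and $f'$ is
\[
B_n^2t_n^2S_n\Bigl(t_n^2\sum_xf(t_nx)f'(t_nx)+O(t_n\xi_n)\Bigr).
\]
If $t_n\xi_n\to0$ along a subsequence, then the limiting covariance is a constant multiple of $\int ff'$. This is impossible, because the limiting two-point function has a positive second moment. The claim follows.

By \eqref{trajectory}, we now have $\log\xi\ge2\pi\beta-O(\log\beta)$ along the sequence. Hence, for any fixed $0\le\varepsilon\le1$,
\[
\log(p\,\xi^{2-\varepsilon})\ge\Bigl(\frac c{R^2}-2\pi\varepsilon\Bigr)\beta-O(\log\beta).
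\]
Taking $\varepsilon=0$ shows that $p\xi^2\to\infty$ when $R=o(\sqrt{\beta/\log\beta})$. If $R$ is fixed, taking $0<\varepsilon<c/(2\pi R^2)$ shows that eventually $p\xi^2\ge\xi^\varepsilon$. The assertions about $\chi$ now follow from \eqref{mainbd}, and the last assertion follows from \eqref{anticonc}.
\end{proof}

\end{document}
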